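# On the Power of Tree-Like Cutting Planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Tseitin formulas were long conjectured to be exponentially hard for Cutting Planes. Dadush and Tiwari refuted this conjecture, and Fleming et al. extended their argument by showing that Cutting Planes simulates any branching proof that removes one face of a polytope at a time. Both translations use derived inequalities many times over, so they leave the conjecture open for *tree-like* Cutting Planes.

We show that it fails there too. Bounded-degree Tseitin formulas have tree-like refutations of length $n^{O(\log n)}$, with coefficients of polylogarithmic bit-length. These are even *input* refutations: every step uses only the preceding line and an axiom.

The result comes from a general simulation. Input Cutting Planes polynomially simulates enumerative branch-and-bound, and it simulates Stabbing Planes proofs of depth $d$, with arbitrary coefficients, in length $n^{O(d)}$. Consequently, Stabbing Planes depth characterizes the logarithm of tree-like Cutting Planes length up to a factor $O(\log n)$. Moreover, every tree-like refutation can be rewritten, at quasi-polynomial cost, so that it keeps only three inequalities in memory.

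## 1 Introduction

A Cutting Planes (CP) proof shows that a system of linear inequalities has no integer solution by adding inequalities and rounding them [CCT87]. Its strength depends on how freely it may return to earlier lines.

- In a *dag-like* proof, a line may be used any number of times.
- In a *tree-like* proof, each derived line is used once.
- In an *input* proof, each step either adds an axiom to the preceding line or rounds the preceding line. This models a cutting plane algorithm that discards each cut as soon as it has found the next.

Tree-like proofs can be exponentially longer than dag-like ones [BEGJ00]. The standard way to bound their length from below goes back to Impagliazzo, Pitassi and Urquhart [IPU94] and has two steps. A tree-like refutation of length $S$ is first balanced into a decision tree of depth $O(\log S)$, which finds a violated axiom by querying linear inequalities. The decision tree is then simulated by a communication protocol. Beame et al. [BFI+18] observed that the first step even produces a proof, in their *Stabbing Planes* (SP) system, which models branch-and-bound.

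This method says nothing useful about the *Tseitin formulas*, the unsatisfiable systems of parity equations associated with a graph. They have SP refutations of depth $O(\log^2 n)$ [BFI+18]. They were nevertheless conjectured to be exponentially hard for CP [CCT87], and on expanders there was good evidence for this:

- they require Chvátal rank $\Omega(n)$ [BGH+06], and depth $\Omega(n)$ even in semantic CP [FGI+21];
- they require exponential size in resolution [Urq87] and in tree-like Lovász–Schrijver [KI06].

Dadush and Tiwari [DT20] disproved the conjecture by translating the branching proof of Beame et al. into a CP refutation of quasi-polynomial length. Fleming et al. [FGI+21] isolated the mechanism. A hyperplane is moved across the polytope one integer level at a time. Each slice it meets is a face of what remains, so a lemma of Schrijver [Sch80] lifts the refutation of the slice to the whole polytope.

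Schrijver's lemma adds a multiple of the inequality defining the face to *every* cut that it lifts. The resulting proofs are therefore dag-like, and unfolding them gives no useful bound. To our knowledge, no subexponential tree-like refutation of the Tseitin formulas on expanders was known. This leaves two questions. Does the conjecture survive for tree-like proofs? And how much is lost when a tree-like proof is balanced into a shallow Stabbing Planes proof?

### 1.1 Our Results

#### Input Refutations of Linear Equations

We answer the first question in the negative.

**Theorem 1.1.** *Let $F$ be the CNF encoding of a system of linear equations modulo a prime $p$ that has no solution over $\mathbb F_p$. Suppose it has $n$ Boolean variables and at most $\Delta$ variables per equation. Then $F$ has an input CP refutation of length $2^{\Delta}(pn)^{O(\log n)}$. If $p$ and $\Delta$ are constant, every coefficient has $O(\log^4 n)$ bits.*

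For bounded-degree Tseitin formulas this matches the length $n^{O(\log n)}$ of the dag-like proofs in [DT20]. The refutation has quasi-polynomial size even with its coefficients written in unary. That appears to be new for dag-like proofs as well, since repeated use of Schrijver's lemma makes coefficients grow quickly (see the conclusion of [FGI+21]).

The refutation is the translation of an *enumerative* branching proof, in which each node branches on all integer values of a linear function. Dadush and Tiwari simulated such proofs in dag-like CP. We show that input proofs suffice.

**Theorem 1.2.** *Input CP polynomially simulates enumerative branching proofs for bounded integer programs. A proof with $T$ nodes in $n$ variables becomes an input refutation of length $O(nT)$.*

#### A Characterization of Tree-Like Cutting Planes

The answer to the second question is that very little is lost.

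**Theorem 1.3.** *If a CNF formula on $n$ variables has an SP refutation of depth $d\ge1$, with arbitrary coefficients, then it has an input CP refutation of length $n^{O(d)}$ whose coefficients have $\mathrm{poly}(n,d)$ bits.*

**Corollary 1.4.** *Let $F$ be an unsatisfiable CNF formula on $n$ variables, with minimum SP depth $d\ge 1$ and minimum tree-like CP length $S$.*

1. *$\Omega(d)\le\log S\le O(d\log n)$.*
2. *$F$ has an input refutation of length $S^{O(\log n)}$.*
3. *If $F$ has a CP refutation of length $L$ and line space $s$, then it has one of length $L^{O(s\log n)}$ and line space $3$.*

An SP proof must certify each of its leaves by linear programming, whereas a decision tree only has to be correct on Boolean inputs. For small coefficients this difference also costs little.

**Theorem 1.5.** *Let $P\subseteq[0,1]^n$ be a system for which a threshold decision tree of depth $d\ge1$ finds a violated axiom on every Boolean input. Suppose all coefficients of the axioms and queries are at most $W$ in absolute value. Then $P$ has an input CP refutation of length $(nW)^{O(d\log n)}$, with coefficients at most $(nW)^{O(d^3\log^3 n)}$.*

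Thus, when coefficients are quasi-polynomially bounded, a formula has a tree-like refutation of quasi-polynomial length exactly when it has a threshold decision tree of polylogarithmic depth.

#### Technique

We follow the face-by-face translation of [DT20, FGI+21]. Inside a slice $f_1=\dots=f_k=0$, that translation remembers one inequality for each level of the branching tree. We pack these into the single line
$$w_1f_1+\dots+w_kf_k\ge0,\qquad w_1\gg\dots\gg w_k>0,$$
which says, on integer points, that $(f_1,\dots,f_k)$ is lexicographically non-negative.

Reasoning inside the slice needs the individual equations $f_j=0$. Extracting them would use the packed line several times, so we never extract them. Instead, a multiple of $f_j$ required by Farkas' lemma is absorbed into the weight $w_j$. The weights drift, but they stay widely separated.

The remaining difficulty is to move on to the next slice, which needs integer weights with $w_k=1$. A rounding lemma (Lemma 3.4) restores this form with one cut.

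### 1.2 Related Work

**Branching versus cutting.** The binary search for a violated equation is due to Beame et al. [BFI+18] and was extended to finite fields in [FGI+21]. Fleming et al. proved that SP restricted to *facelike* queries is equivalent to dag-like CP. By the separation in [BEGJ00], Theorem 1.2 cannot extend to all facelike proofs. What we exploit is that every node of an enumerative proof is described by equations alone. Lower bounds for unrestricted SP were proved by Gläser and Pfetsch [GP23].

**Space.** Galesi, Pudlák and Thapen [GPT15] showed that every unsatisfiable CNF has a CP refutation of line space five and exponential length. They store a counter over all assignments in one inequality, and our packed line is an adaptive version of this counter. Length–space trade-offs for CP have been proved through communication complexity [HN12, dRNV16]. For resolution, Papamakarios and Razborov [PR22] related the logarithm of tree-like size to space measures. Corollary 1.4 is an analogue for CP.

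**Large coefficients.** To handle arbitrary queries we use two known tools. One is the decomposition of Frank and Tardos [FT87], which was applied to branching proofs in [DT20]. The other is bit scaling, which underlies the upper bounds on Chvátal rank in the cube [BEHS99, ES03].

## 2 Preliminaries

Logarithms are base two, and $n\ge2$. A *form* is an affine function on $\mathbb R^n$ with integer coefficients. The constant term counts as a coefficient.

**Systems.** A *system* is a finite set of forms $A$, called *axioms* and read as $A\ge0$. It always contains *bounds* $x_i-l_i$ and $u_i-x_i$, with integers $l_i<u_i$, and these define the *box*. We write $P$ both for the system and for its polytope. A CNF formula has box $[0,1]^n$, and each clause gives the axiom "sum of its literals minus one".

**Cutting Planes.** There are two rules.

- *Linear combination.* From $g\ge0$ and $g'\ge0$ derive $\alpha g+\beta g'\ge0$, for integers $\alpha,\beta\ge0$.
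- *Division.* From $qg-c\ge0$, where $g$ is a form and $q\ge1$ and $c$ are integers, derive $g-\lceil c/q\rceil\ge0$.

A refutation ends in $-1\ge0$, and its *length* is its number of lines. A line written with rational coefficients stands for its multiple by a common denominator. The *line space* of a refutation is the largest number of lines held in memory at once, when lines may be downloaded, inferred and erased. An input refutation is tree-like and has line space at most three.

We use Farkas' lemma in the following form.

**Fact 2.1.** *Let $g,f_1,\dots,f_k$ be forms, and suppose $g\ge0$ on the possibly empty polytope $P\cap\{f_1=\dots=f_k=0\}$. Then there is an identity*
$$g+\sum_j c_jf_j=\sum_A y_AA$$
*with rational $c_j$ and rational $y_A\ge0$, at most $n+1$ of the $y_A$ being non-zero. If all the forms involved have $\beta$-bit coefficients, the multipliers can be chosen to have numerators and a common denominator of $\mathrm{poly}(n,\beta)$ bits.*

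No separate constant term is needed, because the bounds generate the positive constants. Together with $-1$ they generate every affine function, which covers the empty case. The size bounds follow from Carathéodory's theorem and Cramer's rule.

**Branching proofs.** An *SP refutation* is a binary tree in which each internal node queries a form $f$ and has two edges, labelled $f\le-1$ and $f\ge0$. At each leaf, $P$ and the inequalities on the path have no common real solution.

A *threshold decision tree* makes the same queries, but each leaf names an axiom. That axiom must be violated by every Boolean point reaching the leaf.

In an *enumerative proof*, each node $u$ has a polytope $P_u$, equal to $P$ at the root, and an integer vector $a$. It has a child $P_u\cap\{ax=v\}$ for each integer $v$ that makes this set non-empty. The proof is a finite tree of this kind.

## 3 Translating Branching Proofs into Input Cutting Planes

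### 3.1 Sweep Trees

We work with a generalization of enumerative proofs in which the moving hyperplane may tilt between slices.

**Definition 3.1.** A *sweep* of a polytope $Q$ is a list of forms $h_1,\dots,h_m$, where $m\geq 0$, together with positive integers $s_1,\dots,s_m$, called *strides*. With the conventions $h_0=1$, $h_{m+1}=-1$ and $s_0=s_{m+1}=1$, we require
$$s_{i+1}h_{i+1}-s_i(h_i-1)\ge0\quad\text{on }Q,\qquad i=0,\dots,m.\tag{1}$$
The sets $Q\cap\{h_i=0\}$, for $1\le i\le m$, are the *slices*.

For $m\ge1$, the first condition says $h_1\ge0$, and the last holds whenever $h_m\le0$. The others ensure that $h_i\ge1$ implies $h_{i+1}\ge0$. Hence every integer point of $Q$ lies in a slice. A sweep with $m=0$ asserts that $Q$ is empty.

**Definition 3.2.** A *sweep tree* for $P$ is a finite rooted tree with ordered children, whose edges are labelled by forms. A node $u$ reached along edges $f_1,\dots,f_k$ has the polytope $P_u=P\cap\{f_1=\dots=f_k=0\}$. The labels of its outgoing edges, with given strides, must be a sweep of $P_u$. Each condition (1) comes with a *certificate*
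$$s_{i+1}h_{i+1}-s_i(h_i-1)+\sum_{j\le k}c_jf_j=\sum_Ay_AA\tag{2}$$
as in Fact 2.1. The tree has *weight* $W$ if $W$ bounds the absolute values of the following: all coefficients of axioms and labels, all strides, and the numerators and common denominator of each certificate.

All of our upper bounds follow from the next theorem.

**Theorem 3.3.** *If $P$ has a sweep tree with $T$ nodes, depth at most $D\ge1$ and weight $W$, then $P$ has an input refutation of length $O(nT)$. Every integer in it has absolute value at most $(nTW)^{O(D^2)}$.*

The proof needs one technical lemma. It says that widely separated weights can be made integral, with last weight one, while their ratios barely change.

**Lemma 3.4 (Rounding).** *Let $f_1,\dots,f_k$ be forms with $|f_j|\le B$ on the box, where $B\ge1$. Let $0<\varepsilon\le1/3$ and $w_1,\dots,w_k>0$ be rational, and suppose that*
$$r_j:=w_j/w_{j+1}>2kB/\varepsilon\qquad\text{for all }j<k.$$
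*Define $N_k=1$ and $N_j=\lceil r_jN_{j+1}\rceil$ for $j<k$. Then $r_j\le N_j/N_{j+1}<r_j+1$, and there is an input derivation of length $O(n)$*
$$\text{from}\quad\sum_jw_jf_j\ge\varepsilon w_k\quad\text{to}\quad\sum_jN_jf_j\ge1.$$

We first derive the theorem from the lemma, and prove the lemma in Section 3.3.

### 3.2 The Simulation

*Proof of Theorem 3.3.* Every label is bounded on the box by $B=(n+1)W^2$. Set
$$\Gamma=100\,TBW,\qquad G_j=\Gamma^{D+1-j}\quad(1\le j\le D).$$

We traverse the tree depth-first, holding one line and a list of weights. Let $u$ be a node at depth $k$, with path labels $f_1,\dots,f_k$ and sweep $h_1,\dots,h_m$. The procedure $\mathrm{Visit}(u)$ receives the line $\sum_{j\le k}w_jf_j\ge0$. It returns a line $\sum_{j\le k}w_jf_j\ge w_{k+1}$, in which the weights may have changed.

1. **Open.** Set $w_{k+1}:=w_k/G_k$, or $w_1:=1$ if $u$ is the root. Set $i:=0$. Since $h_0-1=0$, the current line is
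$$\sum_{j\le k}w_jf_j+w_{k+1}(h_i-1)\ge0.\tag{3}$$

2. **Advance.** Let $t=w_{k+1}/s_i$. Add $t$ times the right-hand side of (2) to the current line, one axiom at a time. Update $w_j:=w_j+tc_j$ for $j\le k$, and $w_{k+1}:=ts_{i+1}$. The terms in $h_i-1$ cancel, so the line becomes
$$\sum_{j\le k}w_jf_j+w_{k+1}h_{i+1}\ge0.$$
Increase $i$ by one. If now $i=m+1$, then $h_i=-1$, and we return this line.

3. **Recurse.** Visit the $i$th child, for which $f_{k+1}=h_i$. This returns $\sum_{j\le k+1}w_jf_j\ge w_{k+2}$.

4. **Round.** Apply Lemma 3.4 to this line, with $\varepsilon=w_{k+2}/w_{k+1}$. Replace $w_1,\dots,w_{k+1}$ by $N_1,\dots,N_{k+1}$ and discard $w_{k+2}$. Because $N_{k+1}=1$, the new line is exactly (3). Go to step 2.

We call $\mathrm{Visit}$ at the root with the line $0\ge0$. It returns $0\ge w_1$ with $w_1>0$, and a final division gives $-1\ge0$. In total there are $2T-1$ Advance steps and $T-1$ Round steps. Each is an input derivation of length $O(n)$.

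It remains to check that the weights stay positive and that Lemma 3.4 always applies. Let $\sigma_j$ be the stride $s_i$ at the current position $i$ of the call that opened $w_j$. Whenever $w_j$ and $w_{j+1}$ are both defined, define the *gap*
$$\rho_j=\sigma_{j+1}\,w_j/w_{j+1}.$$

**Claim.** *At all times the weights are positive and $G_j/2\le\rho_j\le2G_j$. The hypotheses of Lemma 3.4 hold at every Round step.*

*Proof of Claim.* We use induction on the steps. While the gap bounds hold,
$$r_j=\frac{w_j}{w_{j+1}}\ge\frac{G_j}{2W}\ge\frac{\Gamma}{2W}\ge50T.\tag{4}$$
In particular, the weights are decreasing. Each gap $\rho_j$ equals $G_j$ when it is opened. We show that every Advance or Round step changes each gap by a factor between $e^{-1/(10T)}$ and $e^{1/(10T)}$. This suffices, since there are fewer than $3T$ such steps and $e^{3/10}<2$.

Consider an Advance step at depth $k\ge1$. (At the root there are no gaps, and $w_1$ stays positive.) The step leaves $w_{k+1}/\sigma_{k+1}=t$ unchanged. For $j\le k$,
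$$\frac{|tc_j|}{w_j}\le\frac{tW}{w_k}=\frac{W}{\rho_k}\le\frac{2W}{\Gamma}\le\frac1{50T}.$$
So each of $w_1,\dots,w_k$ changes by a factor within $1\pm1/(50T)$, and the gaps change by no more than claimed.

Now consider the Round step that follows the return from a node at depth $\ell$, where $1\le \ell\le D$. That call ended with stride $s_{m+1}=1$, so $\varepsilon=1/\rho_\ell$. Hence
$$\frac1{2G_\ell}\le\varepsilon\le\frac2\Gamma\le\frac13.$$
For $j<\ell$ we have $G_j\ge\Gamma G_\ell$. Using (4) and $\ell\le T$,
$$r_j\ge\frac{\Gamma G_\ell}{2W}=50\,TBG_\ell>4\ell BG_\ell\ge\frac{2\ell B}{\varepsilon}.$$
So Lemma 3.4 applies. It multiplies each remaining gap by a factor between $1$ and $1+1/r_j\le1+1/(50T)$. ∎

Finally we bound the numbers. Just after a Round step the weights are integers and the last of them is $1$. By the Claim, all are at most $\prod_j2G_j=\Gamma^{O(D^2)}$.

From the start, or from one Round step, until the next Round step, the procedure opens each depth at most once and advances at most $D+1$ times. Opening multiplies the common denominator by some $G_j$, and advancing multiplies it by at most $W^2$. In the same period the largest weight $w_1$ grows by a factor at most $2W$.

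Thus all weights and multipliers have numerators and a common denominator bounded by $\Gamma^{O(D^2)}$. The multipliers in the proof of Lemma 3.4 are obtained from the weights and labels by a bounded number of arithmetic operations per term, over a common denominator of the same order, so they obey this bound too. Since $\Gamma=(nTW)^{O(1)}$, the theorem follows. ∎

*Proof of Theorem 1.2.* Let $u$ be a node of the enumerative proof with $P_u\neq\emptyset$, and suppose $ax$ ranges over $[l,r]$ on $P_u$. The forms $ax-v$, for $v=\lfloor l\rfloor,\dots,\lceil r\rceil$, with all strides $1$, are a sweep of $P_u$. At most two of its slices are not children of $u$. Those slices are empty, and we add them as leaves.

The result is a sweep tree with at most $3T$ nodes. By Fact 2.1, $\log W$ is polynomial in the bit-length of the system and the given proof. Theorem 3.3 now gives length $O(nT)$ and polynomial bit-length. ∎

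### 3.3 Proof of Lemma 3.4

The bounds on $N_j/N_{j+1}$ follow from the definition and $N_{j+1}\ge1$. Scale the line so that $w_k=1$. We choose the multiplier that makes the *largest* weight exact, and let the errors fall on the smaller weights. Put
$$\lambda=N_1/w_1,\qquad e_j=\lambda w_j-N_j.$$

We claim that $0\le e_j<\varepsilon/(kB)$ for every $j$. This holds for $e_1=0$. Suppose it holds for some $j<k$. Since $\lambda w_{j+1}=(N_j+e_j)/r_j$,
$$e_{j+1}=\frac{(N_j-r_jN_{j+1})+e_j}{r_j}.$$
The bracket lies in $[0,1)$, and so does $e_j$. Therefore $0\le e_{j+1}<2/r_j<\varepsilon/(kB)$, which proves the claim.

It follows that $\lambda=1+e_k\in[1,2)$, and that $E=\sum_je_jf_j$ satisfies $|E|<\varepsilon$ on the box. Let $M$ be the maximum of $E$ on the box. Then $M-E$ is a non-negative combination of at most $n$ bounds.

Multiply the given line by $\lambda$ and add these bounds one at a time. Because $\lambda\sum_jw_jf_j-E=\sum_jN_jf_j$, we obtain
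$$\sum_jN_jf_j\ge\lambda\varepsilon-M,\qquad\text{where}\quad0<\lambda\varepsilon-M<3\varepsilon\le1.$$
The left-hand side is a form, so one division yields $\sum_jN_jf_j\ge1$. ∎

## 4 Refutations of Linear Equations

We now prove Theorem 1.1. The CNF encoding has one clause for each equation and each Boolean assignment to its variables that violates it. The tree we use is the binary search of [BFI+18, FGI+21]. We describe it in full because the coefficient bound depends on its certificates.

To *enumerate* a form $g$ at a node means to use the sweep $g-v$, with strides $1$, as $v$ runs through the integers from the minimum to the maximum of $g$ on the box. The first and last conditions in (1) are certified by the bounds, with the absolute values of the coefficients of $g$ as multipliers. The other conditions read $0\ge0$. So only the leaves need attention.

*Proof of Theorem 1.1.* Some set $I$ of at most $n+1$ equations has a linear combination, with non-zero multipliers, that reads $0\equiv c$ with $c\not\equiv0\pmod p$. Scale the equations by these multipliers. Write the $i$th as $E_i\equiv0$, where $E_i$ is a form with coefficients in $\{0,\dots,p-1\}$. For $J\subseteq I$ put $E_J=\sum_{i\in J}E_i$. Then
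$$E_I=pg+r$$
for a form $g$ and an integer $0<r<p$.

We maintain a set $J\subseteq I$ and an integer $e\not\equiv0\pmod p$, with the following invariant: *$E_J-e$ is an integer combination of the labels on the current path, with coefficients at most $p$ in absolute value.*

1. At the root, enumerate $g$. In the child labelled $g-v$, take $J=I$ and $e=pv+r$.
2. While $|J|>1$, split $J$ into halves $J_1,J_2$ and enumerate $E_{J_1}$. In the child labelled $E_{J_1}-v$, continue with $(J_1,v)$ if $v\not\equiv0\pmod p$, and with $(J_2,e-v)$ otherwise. The invariant is preserved, since $E_{J_2}-(e-v)=(E_J-e)-(E_{J_1}-v)$.
3. When $J=\{i\}$, enumerate each variable of $E_i$.

At a leaf, the path contains the labels $x_j-\alpha_j$ for some Boolean assignment $\alpha$ to the variables of $E_i$. There are two cases.

- If $E_i(\alpha)\ne e$, then the non-zero integer $E_i(\alpha)-e$ is a combination of path labels with coefficients at most $p$ in absolute value. Dividing by this integer gives an identity $-1+\sum_jc_jf_j=0$.
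- If $E_i(\alpha)=e$, then $\alpha$ violates the $i$th equation. The axiom of the clause excluding $\alpha$ equals $-1+\sum_j\pm(x_j-\alpha_j)$.

In both cases we have a certificate for the empty sweep.

Steps 1 and 2 take $O(\log n)$ levels, each with $O(pn\Delta)$ children per node. Step 3 takes at most $\Delta\le n$ binary levels. Hence
$$T=2^\Delta(pn)^{O(\log n)},\qquad D=O(\log n)+\Delta,\qquad W=(pn)^{O(1)}.$$
Theorem 3.3 gives the stated length. For constant $p$ and $\Delta$, the coefficients have $O(D^2\log(nTW))=O(\log^4n)$ bits. ∎

## 5 Tree-Like Length and the Depth of Stabbing Planes

Throughout this section the box is $[0,1]^n$.

### 5.1 Simulating a Query by Sweeps

A query with large coefficients has too many values to enumerate. We replace it by polynomially many slices, on each of which the answer is constant. The first lemma does this for coefficients of moderate bit-length.

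**Lemma 5.1.** *Let $g$ be a form whose coefficients have absolute value less than $2^K$. Then the cube has a sweep with $O(n(K+1))$ slices, whose coefficients and strides have $O(K+\log n)$ bits. One slice is $g=0$. Every other slice is contained in $\{g\le-1\}$ or in $\{g\ge1\}$.*

*Proof.* For $0\le k\le K$, obtain $U_k$ from $g/2^k$ by rounding every coefficient up. Obtain $L_k$ from $(g-1)/2^k$ by rounding every coefficient down. Then $U_0=g$ and $L_0=g-1$. On the cube,
$$g\le2^kU_k,\qquad U_{k-1}\ge2U_k-(n+1),\qquad U_K\ge0,$$
$$2^kL_k\le g-1,\qquad 2L_{k+1}\ge L_k-(n+1),\qquad L_K\le0.$$
The sweep has three parts.

1. For $k=K,\dots,0$, list $U_k+n+1,\ U_k+n,\ \dots,\ U_k+1$, with stride $2^k$.
2. List $g$, with stride $1$.
3. For $k=0,\dots,K$, list $L_k,\ L_k-1,\ \dots,\ L_k-n$, with stride $2^k$.

Condition (1) holds with equality within each group, and on both sides of $g$. Between groups it follows from the two middle inequalities displayed above. At the two ends it follows from $U_K\ge0$ and $L_K\le0$.

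On a slice of the first part, $g\le2^kU_k\le-1$. On a slice of the third part, $g-1\ge2^kL_k\ge0$. ∎

The second lemma removes the dependence on $K$ by nesting such sweeps.

**Lemma 5.2.** *For every form $f$ there is a tree of sweeps of the cube with depth at most $n+2$ and $O(n^3\log n)$ nodes, whose coefficients and strides have $O(n\log n)$ bits, with the following property. For each leaf, the points of the cube satisfying the equations on its path all lie in $\{f\le-1\}$ or all lie in $\{f\ge0\}$.*

*Proof.* We use the decomposition of Frank and Tardos [FT87]. Identify affine functions with vectors in $\mathbb R^{n+1}$, and let $\|\cdot\|$ be the maximum norm. Put $N=2(n+1)$, $H=N^{n+1}$ and $R_1=f$.

Suppose $\|R_i\|\ge2H$. By Dirichlet's theorem there are an integer $1\le q\le H$ and a form $V_i$ such that $\bigl\|qR_i/\|R_i\|-V_i\bigr\|\le1/N$. Set
$$\lambda_i=\|R_i\|/q\ge2,\qquad R_{i+1}=R_i-\lambda_iV_i.$$
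Then $\|V_i\|\le H$. Also $\|R_{i+1}\|\le\lambda_i/N$, so $|R_{i+1}|\le\lambda_i/2$ on the cube.

The integer coordinates of $qR_i/\|R_i\|$ are matched exactly by $V_i$. These include its zero coordinates and a coordinate of largest absolute value. Hence $R_{i+1}$ has strictly smaller support than $R_i$, and after $r\le n+1$ steps we reach $\|R_{r+1}\|<2H$. Define
$$V_{r+1}=f-\sum_{i\le r}\lfloor\lambda_i\rfloor V_i=R_{r+1}+\sum_{i\le r}(\lambda_i-\lfloor\lambda_i\rfloor)V_i.$$
The first expression shows that $V_{r+1}$ is a form. The second shows that $\|V_{r+1}\|<(n+3)H$.

Apply Lemma 5.1 to $V_1$. Below the slice $V_1=0$ apply it to $V_2$, and continue in this way up to $V_{r+1}$. Each sweep has $K=O(n\log n)$, which gives the size bounds.

Consider a leaf of the $i$th sweep, so that $V_1=\dots=V_{i-1}=0$ on its path. If $i\le r$, then $f=\lambda_iV_i+R_{i+1}$ there. Either $V_i\le-1$ on the whole slice, which gives $f\le-\lambda_i/2\le-1$, or $V_i\ge1$ on the whole slice, which gives $f\ge0$. If $i=r+1$, then $f=V_{r+1}$, and Lemma 5.1 gives the conclusion directly. ∎

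*Proof of Theorem 1.3.* Replace the first query of the SP refutation by the tree from Lemma 5.2. At each leaf of that tree, continue recursively with the subproof for the side containing the leaf. A sweep of the cube is a sweep of every polytope inside it. The polytope at each final leaf is contained in the polytope of an SP leaf, so it is empty.

We obtain a sweep tree with $n^{O(d)}$ nodes and depth at most $d(n+2)$. Its labels and strides have $O(n\log n)$ bits, so Fact 2.1 supplies certificates with $\log W=\mathrm{poly}(n)$. Now apply Theorem 3.3. ∎

### 5.2 Threshold Decision Trees

*Proof of Theorem 1.5.* We build a sweep tree in three phases, using only enumeration.

First, follow the decision tree, enumerating each queried form. Its value determines the answer, so we arrive at a leaf naming an axiom $A$.

Second, enumerate $A$. If its value is negative, the polytope is empty. Otherwise the path labels give a system $Mx=b$ of at most $d+1$ equations. This system has no Boolean solution, since a solution would reach the leaf and satisfy $A\ge0$.

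Third, we refute this system by binary search over the variables. We maintain a set $J\subseteq[n]$ and an integer vector $b_J$ with two properties:

- the system $M_Jx_J=b_J$, formed from the columns in $J$, has no Boolean solution;
- each entry of $M_Jx_J-b_J$ is a combination of path labels with coefficients in $\{0,\pm1\}$.

Start with $J=[n]$. While $|J|>1$, split $J$ into halves $J_1,J_2$ and enumerate the entries of $M_{J_1}x_{J_1}$. If their values are $v$, then one of the systems $M_{J_1}x_{J_1}=v$ and $M_{J_2}x_{J_2}=b_J-v$ has no Boolean solution. Continue with that one.

When $|J|=1$, enumerate the remaining variable. In each child some equation fails. This expresses a non-zero integer as a combination of path labels with coefficients at most $W$ in absolute value, which certifies that the child is empty.

The tree has depth $O(d\log n)$, each node has $O(nW)$ children, and its weight is $(nW)^{O(1)}$. Theorem 3.3 completes the proof. ∎

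### 5.3 Applications

Corollary 1.4 needs the converse simulations, which are due to Beame et al. [BFI+18], following [IPU94, HN12]. We include the short proofs.

**Lemma 5.3.** *A tree-like CP refutation of length $S$ yields an SP refutation of depth $O(\log S)$. A CP refutation of length $L$ and line space $s$ yields one of depth $O(s\log L)$.*

*Proof.* The polytope of an SP node is empty if its path asserts that an axiom is false. It is also empty if the path asserts that the premises of an inference are true and its conclusion is false. For division, this is because $qg\ge c$ contradicts $g\le\lceil c/q\rceil-1$ over the reals. It therefore suffices to locate such an axiom or inference.

For a tree-like refutation, maintain a subtree whose root is false and whose leaves are axioms or have been asserted true. Query a line that splits this subtree in a balanced way. If the line is false, keep its derivation. If it is true, delete its derivation. After $O(\log S)$ queries the subtree has constant size, and we query all of its lines.

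For a refutation of space $s$, maintain two memory states: an earlier one whose lines are all true, and a later one with a false line. Query every line of the state halfway between them, and keep the appropriate half. After $O(\log L)$ rounds the two states are consecutive, and the false line is an axiom or is inferred from true lines. ∎

*Proof of Corollary 1.4.* Lemma 5.3 gives $d=O(\log S)$. Theorem 1.3 gives an input refutation, and hence a tree-like one, of length $n^{O(d)}\le S^{O(\log n)}$. This proves parts 1 and 2. For part 3, Lemma 5.3 gives $d=O(s\log L)$, and an input refutation has line space three. ∎

The same balancing argument turns a tree-like *semantic* CP refutation, in which any inference from two premises that is sound on Boolean points is allowed, into a threshold decision tree. Theorem 1.5 then gives the following.

**Corollary 5.4.** *If a CNF formula has a tree-like semantic CP refutation of length $S\geq 2$ with coefficients at most $W$ in absolute value, then it has a syntactic input refutation of length $(nW)^{O(\log S\log n)}$.*

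Some dependence on $W$ in Theorem 1.5 is unavoidable. Filmus, Hrubeš and Lauria [FHL16] give systems of linear equations with no Boolean solution that are exponentially hard even for dag-like CP. With exponentially large weights, binary search finds a violated equation of such a system in $O(\log n)$ threshold queries.

## 6 Conclusion

For the Tseitin formulas, the reuse of lines in the known Cutting Planes refutations is unnecessary. More generally, tree-like CP, input CP, constant-space CP and Stabbing Planes of polylogarithmic depth refute the same CNF families at quasi-polynomial cost.

We leave three questions. Does input CP simulate tree-like CP *polynomially*? Is the factor $\log n$ in Corollary 1.4(1) necessary? Finally, our Tseitin refutations use coefficients of size $2^{O(\log^4n)}$, and the separation of the weights is essential to the argument. Do tree-like refutations of quasi-polynomial length exist with coefficients polynomial in $n$?

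## References

- **[BEGJ00]** M. L. Bonet, J. L. Esteban, N. Galesi, J. Johannsen. On the relative complexity of resolution refinements and cutting planes proof systems. *SIAM J. Comput.* 30, 2000.
- **[BEHS99]** A. Bockmayr, F. Eisenbrand, M. Hartmann, A. S. Schulz. On the Chvátal rank of polytopes in the 0/1 cube. *Discrete Appl. Math.* 98, 1999.
- **[BFI+18]** P. Beame, N. Fleming, R. Impagliazzo, A. Kolokolova, D. Pankratov, T. Pitassi, R. Robere. Stabbing Planes. *ITCS* 2018. arXiv:1710.03219.
- **[BGH+06]** J. Buresh-Oppenheim, N. Galesi, S. Hoory, A. Magen, T. Pitassi. Rank bounds and integrality gaps for cutting planes procedures. *Theory of Computing* 2, 2006.
- **[CCT87]** W. Cook, C. R. Coullard, G. Turán. On the complexity of cutting-plane proofs. *Discrete Appl. Math.* 18, 1987.
- **[dRNV16]** S. F. de Rezende, J. Nordström, M. Vinyals. How limited interaction hinders real communication (and what it means for proof and circuit complexity). *FOCS* 2016.
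- **[DT20]** D. Dadush, S. Tiwari. On the complexity of branching proofs. *CCC* 2020.
- **[ES03]** F. Eisenbrand, A. S. Schulz. Bounds on the Chvátal rank of polytopes in the 0/1-cube. *Combinatorica* 23, 2003.
- **[FGI+21]** N. Fleming, M. Göös, R. Impagliazzo, T. Pitassi, R. Robere, L.-Y. Tan, A. Wigderson. On the power and limitations of branch and cut. *CCC* 2021; *Theory of Computing* 22(2), 2026. arXiv:2102.05019.
- **[FHL16]** Y. Filmus, P. Hrubeš, M. Lauria. Semantic versus syntactic cutting planes. *STACS* 2016.
- **[FT87]** A. Frank, É. Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. *Combinatorica* 7, 1987.
- **[GP23]** M. Gläser, M. E. Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. arXiv:2308.04320, 2023.
- **[GPT15]** N. Galesi, P. Pudlák, N. Thapen. The space complexity of cutting planes refutations. *CCC* 2015.
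- **[HN12]** T. Huynh, J. Nordström. On the virtue of succinct proofs. *STOC* 2012.
- **[IPU94]** R. Impagliazzo, T. Pitassi, A. Urquhart. Upper and lower bounds for tree-like cutting planes proofs. *LICS* 1994.
- **[KI06]** A. Kojevnikov, D. Itsykson. Lower bounds of static Lovász–Schrijver calculus proofs for Tseitin tautologies. *ICALP* 2006.
- **[PR22]** T. Papamakarios, A. Razborov. Space characterizations of complexity measures and size-space trade-offs in propositional proof systems. *ICALP* 2022.
- **[Sch80]** A. Schrijver. On cutting planes. *Ann. Discrete Math.* 9, 1980.
- **[Urq87]** A. Urquhart. Hard examples for resolution. *J. ACM* 34, 1987.
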